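\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\noi}{\noindent}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\FL}{\mathcal{F}L}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\ka}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\G}{\Gamma}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
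\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}

\title[Periodic cubic NLS with finite measures as initial data]
{The one-dimensional periodic cubic nonlinear Schr\"odinger equation
at the critical regularity: finite measures as initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55, 37K10}

\keywords{nonlinear Schr\"odinger equation; critical regularity; measure data;
Floquet solution; velocity averaging}

\begin{abstract}
We consider the renormalized cubic nonlinear Schr\"odinger equation (NLS) on the circle
at the scaling-critical regularity.
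Given a finite Borel measure, we prove that the solutions with regularized initial data
converge, globally in time, to a limit which does not depend on the regularization.
Each Fourier coefficient converges in $L^q_{\mathrm{loc}}(dt)$ for every $q<\infty$.
No smallness is assumed.
In the focusing case the atoms must have mass less than $\frac\pi2$, and this threshold is sharp.
In particular, for either sign, the solution map extends continuously to the critical space $L^1(\T)$.
We identify the solution for the Dirac delta function up to a time-dependent phase,
and we show that there is no continuous extension to the Fourier-Lebesgue space $\FL^\infty(\T)$.
The proof replaces the NLS flow by a commuting flow with bounded frequencies
and then applies velocity averaging in the spectral parameter.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nonlinear Schr\"odinger equation}

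The subject of this paper is the cubic nonlinear Schr\"odinger equation (NLS) on $\T=\R/\Z$:
\begin{align}
i\dt u+\dx^2u+2\s|u|^2u=0,\qquad (x,t)\in\T\times\R,
\label{NLS}
\end{align}
where $\s=1$ (focusing) or $\s=-1$ (defocusing).
It is completely integrable \cite{ZS}, and Bourgain \cite{BO} proved its global well-posedness in $L^2(\T)$.
For data of infinite mass, a divergent phase prevents the existence of solutions;
see \cite{GO} and \cite[Proposition 1.1]{OW}.
Removing this phase leads to the renormalized cubic NLS:\footnote{The function $\sqrt2u$ solves the equation
in the normalization of \cite{OW}.}
\begin{align}
\begin{cases}
i\dt u+\dx^2u+2\s\N(u)=0\\
u|_{t=0}=u_0,
\end{cases}
\qquad
\N(u)=\bigg(|u|^2-2\int_\T|u|^2dx\bigg)u.
\label{WNLS}
\end{align}

Let $\FL^p(\T)$ be the Fourier-Lebesgue space with the norm $\|\ft f\|_{\ell^p(\Z)}$.
For $p<\infty$, local solutions to \eqref{WNLS} in $\FL^p(\T)$ were constructed by
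Christ \cite{CH} and Gr\"unrock-Herr \cite{GH}.
Oh and Wang \cite{OW2} showed that they are global,
and in \cite{OW} they rebuilt the theory by an infinite iteration of normal form reductions.
All of these spaces are subcritical for the scaling $u\mapsto\ld u(\ld x,\ld^2t)$.
The endpoint $\FL^\infty(\T)$ is critical, and so are $L^1(\T)$ and the space $\M(\T)$ of finite complex Borel measures.
We have
\[
L^1(\T)\subset\M(\T)\subset\FL^\infty(\T)\subset H^s(\T),\qquad s<-\tfrac12,
\]
while a generic integrable function lies neither in $H^{-\frac12}(\T)$ nor in any $\FL^p(\T)$ with $p<\infty$.

The general results known at the critical regularity are negative.
Norm inflation occurs in the critical Sobolev and Fourier-Lebesgue spaces \cite{Kis},
and the problem with the Dirac delta function as initial data is ill-posed among solutions continuous in time;
see \cite{KPV} and \cite[Remark 1.6]{OW}.
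On the real line, the sharp well-posedness theorem of Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HKV}
covers $H^s(\R)$ for $s>-\frac12$.
Critical solutions have been constructed for special data,
such as sums of Dirac masses on a lattice in $\R$ with decaying weights, and perturbations of these \cite{BV, BrV, Gu}.
The periodic delta function describes a regular polygon moving by the vortex filament equation.
De la Hoz and Vega \cite{HV} analyzed it under the assumption that a unique solution exists.
Recently, Deya \cite{De} proved that the Galerkin approximations of the defocusing equation
converge for white noise initial data.
We know of no earlier positive result for \eqref{WNLS} covering all data in a critical space.

\subsection{Main results}

Our aim is to solve \eqref{WNLS} for initial data in $L^1(\T)$ and $\M(\T)$.
As with the sensible weak solutions of \cite[Definition 1.3]{OW},
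a solution is understood as the common limit of smooth solutions.
We change the topology in time: for $1\le q<\infty$ and $T>0$, set $L^q_T=L^q([-T,T])$ and
\[
\|u\|_{X^q_T}=\sup_{n\in\Z}\|\ft u(n,t)\|_{L^q_T}.
\]
This is the $\FL^\infty$-norm with an average in time taken first.

\begin{definition}\label{DEF:tame}\rm
Smooth functions $u_{0,N}$ converge {\it tamely} to $u_0\in\M(\T)$
if they converge in the weak-$*$ topology of $\M(\T)$ and, for every $x_0\in\T$,
\[
\lim_{r\to0}\limsup_{N\to\infty}\int_{|x-x_0|<r}|u_{0,N}|\,dx=|u_0(\{x_0\})|.
\]
\end{definition}

Convolution with any smooth non-negative approximate identity, such as the Fej\'er kernel, gives tame convergence.
So does strong or weak convergence in $L^1(\T)$.

\begin{theorem}\label{THM:1}
Let $u_0\in\M(\T)$. In the focusing case, assume that $|u_0(\{x\})|<\frac\pi2$ for every $x\in\T$.
Then there is a distribution $u$ on $\T\times\R$ with the following property.
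If $u_{0,N}\to u_0$ tamely and $u_N$ is the smooth solution to \eqref{WNLS} with data $u_{0,N}$, then
\[
\sup_N\|u_N\|_{X^q_T}<\infty
\qquad\text{and}\qquad
\ft u_N(n,\cdot)\longrightarrow\ft u(n,\cdot)\quad\text{in }L^q_T
\]
for all $n\in\Z$, $1\le q<\infty$, and $T>0$.
\end{theorem}

It follows that $u\in X^q_T$ and that $u_N\to u$ in $L^q_TH^s(\T)$ for $s<-\frac12$.
By the equation, $\N(u_N)$ converges in the sense of distributions,
and $u$ satisfies \eqref{WNLS} with $\N(u)$ interpreted as this limit.
No further phase correction or spatial translation is involved.

\begin{theorem}\label{THM:2}
Let $\s=\pm1$, $1\le q<\infty$, and $T>0$.
The solution map of \eqref{WNLS} extends uniquely from $C^\infty(\T)$ to a continuous map $L^1(\T)\to X^q_T$.
\end{theorem}

For the delta function $\delta_0$, we can identify the solution up to a phase.

\begin{theorem}\label{THM:3}
Let $u_0=c\,\delta_0$, where $c\in\C$, and $|c|<\frac\pi2$ if $\s=1$.
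Then the solution in Theorem \ref{THM:1} has the form $u(t)=a(t)e^{it\dx^2}\delta_0$, and for almost every $t$,
\[
|a(t)|^2=
\begin{cases}
-2\log\cos|c|,&\s=1,\\
2\log\cosh|c|,&\s=-1.
\end{cases}
\]
\end{theorem}

This justifies the form of the solution that was derived in \cite{HV} from Galilean invariance and assumed uniqueness.
The focusing formula for $|a|$ is the relation between angle and curvature found in \cite{GRV} for self-similar filaments.

The next proposition shows that three features of these results are necessary.

\begin{proposition}\label{PROP:sharp}
\textup{(i)} The convergence in Theorem \ref{THM:1} fails for $q=\infty$.

\smallskip\noi
\textup{(ii)} Let $\s=1$. There are smooth data $u_{0,N}\to\frac\pi2\delta_0$, converging tamely,
such that $|\ft u_N(0,t)|\to\infty$ in measure on every bounded time interval.

\smallskip\noi
\textup{(iii)} Let $\s=\pm1$. There are smooth data with $\|u_{0,N}\|_{\FL^\infty}\to0$
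such that $u_N$ converges to a non-zero limit in the sense of distributions on $\T\times\R$.
\end{proposition}

Thus the theory of \cite{OW} does not extend to $p=\infty$ with the linear norm,
even if only convergence as space-time distributions is required.
The number $\frac\pi2$ is also the $L^1$-threshold for the creation of a soliton on the line \cite{KS}.

\subsection{Riccati equation}

The results above follow from a theorem on a nonlinear version of $\FL^\infty(\T)$.
For $z$ in the upper half-plane, consider the Riccati equation
\begin{align}
\dx\om=2iz\om-\s\cj u-u\om^2.
\label{Ric}
\end{align}
If we drop the last term, the periodic solution satisfies
$\int_\T u\om\,dx=\s\sum_n\frac{|\ft u(n)|^2}{2i(z+\pi n)}$.
The real part of this sum is a constant multiple of a Poisson average of $|\ft u(n)|^2$,
which suggests the following definition.

\begin{definition}\label{DEF:B}\rm
Let $R\ge1$, and write $\wt u(x)=\s\cj{u(-x)}$.
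A function $u\in C^\infty(\T)$ belongs to $\B_R$ if, whenever $\Im z\ge2R$,
the equation \eqref{Ric} has a periodic solution with
\[
\|\om\|_{L^\infty}\le R
\qquad\text{and}\qquad
\sup_{|x-y|\le1}\bigg|\int_x^yu\om\,dx'\bigg|\le R,
\]
and the same holds for $\wt u$. This solution is unique (Subsection \ref{SUBSEC:Floq}). We set
\[
k(z)=z+i\int_\T u\om\,dx,
\qquad
m(x;z)=e^{\phi(x)}\begin{pmatrix}1\\ \om(x)\end{pmatrix},
\]
where $\phi$ is the periodic primitive of $u\om-\int_\T u\om\,dx$ with mean zero.
With $\wt m$ defined in the same way from $\wt u$, we call $(k,m,\wt m)$ the {\it Floquet data} of $u$.
A sequence of Floquet data {\it converges} if $k_N$ converges pointwise
and, for almost every $x$, so do $m_N(x;\cdot)$ and $\wt m_N(x;\cdot)$.
\end{definition}

For a smooth solution with data in $\B_R$,
the periodic solution of \eqref{Ric} continues to all times as a map $\om(x,t;z)$ into the Riemann sphere.
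We write $\dist$ for the spherical distance and put
\[
\zeta=\frac{\om}{1+|\om|^2},\qquad K=6R.
\]

\begin{theorem}\label{THM:4}
\textup{(i)} Smooth solutions to \eqref{WNLS} with data in $\B_R$ satisfy
$\|u\|_{X^q_T}\le C(R,T,q)$ for all $1\le q<\infty$ and $T>0$.

\smallskip\noi
\textup{(ii)} Suppose that $u_{0,N}\in\B_R$ have convergent Floquet data.
Then $\ft u_N(n,\cdot)$ converges in $L^q_T$ for all $n$, $q<\infty$, and $T$.
Moreover, $\om_N(\cdot,\cdot\,;z)$ converges locally in measure on $\T\times\R$ for $\Im z\ge K$.
The limits $u$ and $\om$ depend only on the limit of the Floquet data,
and each Fourier coefficient of $-2\s\ka\cj{\zeta(\cdot,t;i\ka)}$ converges in $L^q_T$
to that of $u$ as $\ka\to\infty$ through dyadic numbers.
\end{theorem}

By Theorem \ref{THM:3}, the Fourier coefficients may jump at $t=0$ when $u_0$ has an atom.
If there are no atoms, the initial data are attained in the variable $\om$.

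\begin{theorem}\label{THM:5}
Let $u_0\in\M(\T)$ have no atoms, let $u_{0,N}\to u_0$ tamely,
and set $\om=\lim_N\om_N$ and $\om_0=\lim_N\om_N|_{t=0}$.
Then $-2\s\ka\cj{\om_0(\cdot\,;i\ka)}\to u_0$ as distributions when $\ka\to\infty$.
For every $z$ with sufficiently large imaginary part,
\[
\lim_{\tau\to0}\fint_{-\tau}^\tau\int_\T\dist\big(\om(x,t;z),\om_0(x;z)\big)\,dx\,dt=0.
\]
\end{theorem}

Let us outline the proof of Theorem \ref{THM:4}.
Let $\psi$ be the growing Floquet solution of the Lax pair, and put $m=e^{i(kx+2k^2t)}\psi$.
The renormalization in \eqref{WNLS} is exactly the one for which $m$ tends to $e_1=(1,0)^{\mathsf T}$ as $z\to\infty$.
Our main task is to make this convergence uniform over $\B_R$ for most times.
Liouville's theorem then identifies the limit of the approximating solutions.

There are three steps.
First, we cut the spectral plane into cells of bounded width
and reduce the phase $2tk^2$ modulo $\Z k+2\pi\Z$ in each cell.
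This represents the evolution up to time $t$ by an isospectral flow with bounded frequencies.
We deduce that the logarithm of the size of $m$ has a nearly conserved mean
and is nearly transported at the velocity $-4\Re z$.
Second, its value at $z=i\ka$ is close to an average over velocities in a range of size $\ka$,
so velocity averaging gains a negative power of $\ka$.
Third, this gain makes the contributions of the dyadic scales to the phase of $m$, and to $u$ itself, summable.
At the critical regularity they would otherwise diverge logarithmically.

Section \ref{SEC:2} deduces the main results from two propositions on smooth solutions.
The first step is carried out in Section \ref{SEC:3}, and the other two in Section \ref{SEC:4}.
Appendix \ref{SEC:A} treats the equation \eqref{Ric} for approximations of a measure.

\begin{remark}\rm
Every bounded set of smooth functions in $\FL^p(\T)$, $p<\infty$, lies in some $\B_R$.
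Indeed, $(2iz-\dx)^{-1}$ maps $\FL^p$ to $\FL^1$ with norm $O((\Im z)^{-\frac1p})$.
Hence \eqref{Ric} can be solved by contraction in $\FL^1$, and $u\om$ is bounded in $\FL^p$.
Theorem \ref{THM:4} therefore covers the data of \cite{OW} as well, although in a weaker topology.
For general $u_0\in L^1(\T)$, we do not prove that $u(t)$ is continuous in $t$ as a distribution.
Nor do we prove that $\N(u)$ can be computed from Fourier truncations of $u$, as in \cite[Definition 1.2]{OW}.
\end{remark}

\begin{remark}\rm
Several ingredients come from earlier work.
Commuting flows built from the diagonal Green's function
are the basis of the method of Killip and Vi\c{s}an \cite{KV, HKV}.
The reduction modulo $\Z k+2\pi\Z$ is a substitute for the periodicity of the angle variables in \cite{GK};
it needs no Birkhoff coordinates and applies to both signs.
The jump relation \eqref{jump} is a Riemann-Hilbert problem,
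and such problems were formulated for periodic data in \cite{MN, BZ}.
Velocity averaging goes back to \cite{GLPS}.
\end{remark}

\section{Proof of the main results}\label{SEC:2}

Implicit constants depend only on $R$ and, where they appear, on $T$, $q$, and $L$.
Constants that may depend on the smooth solution are denoted by $C_u$.
We write $a\wedge b=\min(a,b)$ and use the operator norm for matrices.

\subsection{Floquet solutions for smooth data}\label{SUBSEC:Floq}

Set
\[
\Si=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
U_a=\begin{pmatrix}0&a\\-\s\cj a&0\end{pmatrix},\qquad U=U_{u(x,t)}.
\]
The equation \eqref{WNLS} is the compatibility condition for $\dx\psi=A\psi$, $\dt\psi=B\psi$, where
\begin{align}
A=-iz\Si+U,\qquad
B=2zA+i\Si(\dx U-U^2)-2i\s\|u\|_{L^2}^2\Si.
\label{Lax}
\end{align}
Let $S(y,x;z)$ be the transfer matrix of $\dx\psi=A\psi$ from $x$ to $y$.
We write $M(x;z)=S(x+1,x;z)$ and $\Delta=\frac12\tr M$.
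The entire function $\Delta$ does not depend on $x$ or $t$.

Let $(v|w)=v_1\cj{w_1}+\s v_2\cj{w_2}$, and let $X^\dagger$ be the adjoint of $X$ for this form.
We have $A(\cj z)^\dagger=-A(z)$ and $B(\cj z)^\dagger=-B(z)$.
Hence the transfer matrix $G$ of \eqref{Lax} between any two points of space-time,
which is entire of order at most two, satisfies
\begin{align}
\det G=1,\qquad G(\cj z)^\dagger=G(z)^{-1}.
\label{sym}
\end{align}
Every solution of $\dx\psi=A\psi$ obeys
\begin{align}
\dx(\psi|\psi)=2\Im z\,\big(|\psi_1|^2-\s|\psi_2|^2\big).
\label{mono}
\end{align}
If $\s=1$, this gives $\|M\|\le e^{|\Im z|}$.
If $\s=-1$ and $\Im z>0$, then $(\psi|\psi)$ is strictly increasing.
In that case $M$ has no eigenvalue of modulus one,
and the form is positive on the expanding eigenvector and negative on the contracting one.

Let $u$ be a smooth solution with $u(0)\in\B_R$, and let $\Im z\ge2R$.
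Then $e^{-ikx}m(x;z)$ solves $\dx\psi=A\psi$ at $t=0$ with the multiplier $e^{-ik}$, and
\begin{align}
\Delta=\cos k,\qquad|k(z)-z|\le R.
\label{k1}
\end{align}
Since $\Im k\ge R$, the vector $m$ spans the expanding eigenspace of $M$.
So $\om$ is unique, and $k$ and $m$ are holomorphic in $z$.
Extend this solution to a solution $\psi(x,t;z)$ of \eqref{Lax}, and define
\[
m=e^{i(kx+2k^2t)}\psi,\qquad
\om=\frac{m_2}{m_1},\qquad
b=\frac12\log(m|m),\qquad
\nu=\frac{|m_2|^2}{(m|m)}=\frac{|\om|^2}{1+\s|\om|^2}.
\]
These functions are periodic in $x$. From \eqref{mono}, we obtain
\begin{align}
2\Im z\int_\T\nu\,dx=\s\Im(z-k)\le R,
\qquad
\dx b=-2\s\Im z\,\bigg(\nu-\int_\T\nu\,dx\bigg).
\label{nu}
\end{align}
Consequently,
\begin{align}
\|\dx b\|_{L^1}\le2|k(z)-z|\le2R,\qquad\s\dx b\le R.
\label{BV}
\end{align}
The same computation applies to the expanding Floquet solution of any potential in $L^2(\T)$ with the discriminant $\Delta$.

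The function $\wt u(x,t)=\s\cj{u(-x,-t)}$ also solves \eqref{WNLS}, with the same $k$.
Let $\mm$ be the matrix whose first column is $m(x,t;z)$
and whose second column is $\wt m(-x,-t;z)$ with its two entries exchanged.
Then
\[
\Psi=\mm\,e^{-i(kx+2k^2t)\Si}
\]
is a fundamental solution of \eqref{Lax}.
Every estimate for the first column thus has a counterpart for the second, which we use without comment.
The determinant of $\mm$ depends only on $z$.
For $\Im z\ge K$, \eqref{nu} provides a point $x$ with $\nu(x,0)+\wt\nu(-x,0)\le\frac16$.
Evaluating there, we get
\begin{align}
|\det\mm|\sim1,\qquad\Im z\ge K.
\label{det}
\end{align}

Next, let $|z|\to\infty$ in the region $\Im z\ge2R$, with $u$ fixed and $t$ bounded.
The first two terms of the formal expansion of $\om$ in $z^{-1}$ solve \eqref{Ric} up to $O(|z|^{-2})$.
Since $(2iz-\dx)^{-1}$ has norm at most $\frac14$ on $L^\infty(\T)$,
a contraction argument yields $\om=\frac{\s\cj u}{2iz}+O(|z|^{-2})$.
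Therefore $k^2=z^2+\s\|u\|_{L^2}^2+O(|z|^{-1})$, and
\[
\dt\log\psi_1=-2iz^2+i\s|u|^2-2i\s\|u\|_{L^2}^2+(2zu+i\dx u)\om=-2ik^2+O(|z|^{-1}).
\]
We conclude that
\begin{align}
\|\mm-\Id\|+|k-z|+|2iz\om-\s\cj u|\le C_u|z|^{-1}\qquad\text{for large }|z|.
\label{asymp}
\end{align}

The following two propositions are versions of \eqref{asymp} that are uniform in $u$.
In both, $u$ is any smooth solution with $u(0)\in\B_R$, and $\ka\ge2K$ is dyadic.

\begin{proposition}\label{PROP:main}
Let $T>0$, $L\ge1$, and $1\le q<\infty$. Then
\begin{align}
|b(x,t;z)|\les1\qquad\text{for }|t|\le T,\ \Im z\ge K.
\label{P1}
\end{align}
There is $\gamma=\gamma(q)>0$ such that
\begin{align}
\int_{-T}^T1\wedge\|\mm(\cdot,t;i\ka)-\Id\|_{L^\infty}\,dt&\les\ka^{-\gamma},
\label{P2}\\
\big\|\s\cj{\ft u(n,t)}-2i(i\ka+\pi n)\,\ft\zeta(-n,t;i\ka)\big\|_{L^q_T}&\les\ka^{-\gamma}
\qquad\text{for }|n|\le L\ka.
\label{P3}
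\end{align}
Moreover, uniformly in $u$,
\begin{align}
\lim_{\ka\to\infty}\bigg\|\sum_{n\in\Z}\frac{\ka|\ft u(n,t)|^2}{\ka^2+\pi^2n^2}
-2\s\big(\ka-\Im k(i\ka)\big)\bigg\|_{L^1_T}=0.
\label{P4}
\end{align}
\end{proposition}

\begin{proposition}\label{PROP:short}
Suppose that $|k(z)-z|+\|\mm(\cdot,0;z)-\Id\|_{L^\infty}\le\eps\le1$ for $\Im z\ge\frac\ka2$.
Then, for $0<\tau\le\ka^{-1}$,
\[
\fint_{-\tau}^\tau\int_\T1\wedge\|\mm(x,t;i\ka)-\Id\|\,dx\,dt\les\eps^{\frac12}+\ka^{-\frac1{12}}.
\]
\end{proposition}

We prove these propositions in Sections \ref{SEC:3} and \ref{SEC:4}, and take them for granted until then.
Two more facts will be used repeatedly.
The first is Galilean invariance. With $\vartheta=2\pi nx+4\pi^2n^2t$, the function
$u^{(n)}(x,t)=e^{-i\vartheta}u(x+4\pi nt,t)$ solves \eqref{WNLS}, and
\begin{align}
\begin{split}
\ft{u^{(n)}}(0,t)&=e^{4\pi^2in^2t}\,\ft u(n,t),\\
\om^{(n)}(x,t;z+\pi n)&=e^{i\vartheta}\om(x+4\pi nt,t;z).
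\end{split}
\label{Gal}
\end{align}
In particular, $u^{(n)}(0)\in\B_R$.
The second is the Phragm\'en-Lindel\"of principle:
a holomorphic function of finite order in a horizontal strip is bounded there by its supremum over the two boundary lines.

\subsection{Convergence of smooth solutions: Proof of Theorem \ref{THM:4}}

\begin{lemma}\label{LEM:rigid}
Let $u_N$ and $u_N'$ be smooth solutions with data in $\B_R$, let $x\in\T$, and let $t_N,t_N'\to t$.
Suppose that $k_N$ and $k_N'$ have a common pointwise limit,
and that the same is true of $\mm_N(x,0;\cdot)$ and $\mm_N'(x,0;\cdot)$.
Suppose also that, for some $\ka\ge K$ and $\eps\le\frac14$,
\begin{align}
\|\mm_N(x,t_N;z)-\Id\|\le\eps,\qquad\|\mm'_N(x,t'_N;z)-\Id\|\le\eps
\label{three}
\end{align}
for $z\in\{i\ka,2i\ka,4i\ka\}$.
Then there is an absolute constant $C$ such that
\[
\limsup_{N\to\infty}\dist\big(\om_N(x,t_N;z),\om_N'(x,t_N';z)\big)\le C\eps
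\qquad\text{if }\Im z\ge K,\ |z|\le\ka.
\]
\end{lemma}

\begin{proof}
We claim that $\|\mm_N(x,t_N;z)^{\pm1}\|\le C_\ka\jb z$ for $\Im z\ge K$, uniformly in $N$.
For $\s=1$, this follows from \eqref{P1} and \eqref{det}.
For $\s=-1$, we have $|m|^2=e^{2b}\frac{1+|\om|^2}{1-|\om|^2}$.
Here $\om$ maps $\{\Im z>2R\}$ into the unit disc, and $|\om(i\ka)|\le\frac13$ by \eqref{three}.
The Schwarz-Pick lemma gives $(1-|\om|)^{-1}\le C_\ka\jb z^2$, and the claim follows.

The entire function $G_N=\Psi_N(x,t_N)\Psi_N(x,0)^{-1}$ satisfies
\begin{align}
\mm_N(x,t_N;z)=G_N(z)\,\mm_N(x,0;z)\,e^{2ik_N^2t_N\Si},\qquad\Im z\ge K.
\label{GN}
\end{align}
The matrices $\mm_N(x,0;z)^{\pm1}$ are uniformly bounded.
By the claim and \eqref{sym}, we get $\|G_N\|\le e^{C\jb z^2}$ for $|\Im z|\ge K$, uniformly in $N$.
The Phragm\'en-Lindel\"of principle for $e^{-Cz^2}G_N$ extends a bound of this form to $\C$.

Pass to a subsequence realizing the upper limit, and along which $G_N\to G$ and $G_N'\to G'$ locally uniformly.
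By \eqref{GN}, the matrices $\mm_N(x,t_N)$ and $\mm_N'(x,t_N')$ converge to limits $\mm$ and $\mm'$ with
$\mm'=E\mm$, where $E=G'G^{-1}$.
The entire function $E$ has finite order and is $O(\jb z^2)$ for $|\Im z|\ge K$.
By the Phragm\'en-Lindel\"of principle and Liouville's theorem, it is a polynomial of degree at most two.
By \eqref{three}, $E=\Id+O(\eps)$ at $i\ka$, $2i\ka$, and $4i\ka$.
Lagrange interpolation gives $E=\Id+O(\eps)$ for $|z|\le\ka$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:4}]
Use \eqref{P3} with $n=0$ and a fixed $\ka$. Since $|\zeta|\le1$, we obtain $\|\ft u(0,\cdot)\|_{L^q_T}\les1$.
Part (i) now follows from \eqref{Gal}.

For (ii), let $u_N$ and $u_N'$ be two sequences whose Floquet data have the same limit.
Fix $z$, $T$, and $\eps\le\frac14$.
By \eqref{P2}, there is $\ka\ge|z|$ such that, for each $N$,
the inequalities \eqref{three} with $t_N=t_N'=t$ hold outside a set of $(x,t)\in\T\times[-T,T]$ of measure at most $\eps$.
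For almost every $(x,t)$, apply Lemma \ref{LEM:rigid} along those $N$ for which they hold.
The reverse Fatou lemma gives
\[
\limsup_{N\to\infty}\int_{-T}^T\int_\T\dist\big(\om_N(x,t;z),\om_N'(x,t;z)\big)\,dx\,dt\les\eps.
\]
Since $\eps$ is arbitrary and the two sequences may be any subsequences of a given one,
$\om_N$ converges in measure, and its limit depends only on the limiting Floquet data.
Hence the Fourier coefficients of $\zeta_N(\cdot,t;i\ka)$ converge in $L^q_T$ for each $\ka$.
The estimate \eqref{P3} is uniform in $N$.
So $\ft u_N(n,\cdot)$ is Cauchy in $L^q_T$, and \eqref{P3} also holds for the limits.
Letting $\ka\to\infty$ gives the last assertion.
\end{proof}

\subsection{Finite measures: Proofs of Theorems \ref{THM:1}, \ref{THM:2}, and \ref{THM:5}}

\begin{proof}[Proof of Theorem \ref{THM:1}]
By Lemma \ref{LEM:A}, a tamely convergent sequence lies in some $\B_R$ and has convergent Floquet data.
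Thus Theorem \ref{THM:4} applies.
Two such sequences can be interlaced, so the limit depends only on $u_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
By density, it suffices to show that $\|u_N-u_N'\|_{X^q_T}\to0$
whenever smooth data $u_{0,N}$ and $u_{0,N}'$ converge in $L^1(\T)$ to the same function.
Suppose instead that $\|\ft u_N(n_N,\cdot)-\ft{u'_N}(n_N,\cdot)\|_{L^q_T}\ge\eps>0$ along a subsequence.
We may assume that $n_N$ is constant or that $|n_N|\to\infty$.
In both cases, $e^{-2\pi in_Nx}u_{0,N}$ and $e^{-2\pi in_Nx}u'_{0,N}$ converge tamely to a common limit in $L^1(\T)$.
(In the second case the limit is zero, by the Riemann-Lebesgue lemma.)
Theorem \ref{THM:1} for the zeroth coefficient and \eqref{Gal} give a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:5}]
By Lemma \ref{LEM:A}, $\|\om_N(\cdot,0;i\ka)\|_{L^\infty}\to0$ as $\ka\to\infty$, uniformly in $N$.
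Since $u_{0,N}$ is bounded in $L^1(\T)$, the first assertion follows from \eqref{Ric}.

Fix $z$ and a sequence $\tau_N\to0$.
After passing to a subsequence of the approximating solutions, we may assume that
the integral of $\dist(\om_N,\om)$ over $\T\times[-1,1]$ is $o(\tau_N)$.
Let $\eps\le\frac14$.
By Lemma \ref{LEM:A} and Proposition \ref{PROP:short}, there is $\ka\ge|z|$ with the following property.
For each large $N$, the inequalities \eqref{three} with $u_N'=u_N$, $t_N=s\tau_N$, and $t_N'=0$
hold outside a set of $(x,s)\in\T\times[-1,1]$ of measure at most $\eps$.
As before, Lemma \ref{LEM:rigid} yields
\[
\limsup_{N\to\infty}\int_{-1}^1\int_\T\dist\big(\om_N(x,s\tau_N;z),\om_N(x,0;z)\big)\,dx\,ds\les\eps.
\]
This proves the second assertion.
\end{proof}

\subsection{On the Dirac delta function}

\begin{proof}[Proof of Theorem \ref{THM:3}]
If $u_{0,N}\to c\,\delta_0$ tamely, then so does $e^{-2\pi inx}u_{0,N}$.
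By Theorem \ref{THM:1} and \eqref{Gal}, the function $a(t)=e^{4\pi^2in^2t}\ft u(n,t)$ is independent of $n$.
Put $C_c=\cos|c|$ if $\s=1$ and $C_c=\cosh|c|$ if $\s=-1$.
By the proof of Lemma \ref{LEM:A}, the discriminants converge to
$\frac12\tr(e^{-iz\Si}\exp U_c)=C_c\cos z$.
Hence $k=\lim k_N$ satisfies $\Im k(i\ka)-\ka\to\log C_c$ as $\ka\to\infty$.
Now let $N\to\infty$ and then $\ka\to\infty$ in \eqref{P4}.
Since $\sum_n\frac{\ka}{\ka^2+\pi^2n^2}=\coth\ka$, we obtain $|a(t)|^2=-2\s\log C_c$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:sharp}]
(i) Take $u_0=c\,\delta_0$ with $c\ne0$.
If $\ft u_N(0,\cdot)$ converged uniformly near $t=0$, then $a$ would be continuous there with $a(0)=c$.
This is impossible, because $-2\s\log C_c\ne|c|^2$.

\smallskip\noi
(ii) Let $c_N\uparrow\frac\pi2$, and let $a_N$ be the amplitude corresponding to $c_N\delta_0$.
Take $u_{0,N}$ to be $c_N$ times a Fej\'er kernel of order at least $N$,
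with the order so large that $\|\ft u_N(0,\cdot)-a_N\|_{L^1([-N,N])}\le1$.
Since $|a_N|^2=-2\log\cos c_N\to\infty$, these data have the required properties.

\smallskip\noi
(iii) We imitate a delta function by many small bumps at different scales.
Fix a small absolute constant $c>0$.
Let $\mathcal G=SU(2)$ if $\s=1$ and $\mathcal G=SU(1,1)$ if $\s=-1$.
Since $[U_1,U_i]=2i\s\Si$ and $[i\Si,U_a]=2U_{ia}$,
the elements $(U_1,1)$ and $(U_i,i)$ generate the Lie algebra of $\mathcal G\times\C$.
By Chow's theorem \cite{Chow}, every point close to the identity is then reached
by following the corresponding invariant vector fields, forward or backward, for a short total time.
After a smooth reparametrization, we obtain $w=w_N\in C_c^\infty((0,1))$ such that
\[
\int w\,dx=0,\qquad S_w(1,0;0)=\exp U_{c/N},\qquad\eps_N:=\|w\|_{L^1}\to0.
\]

For $\Im z\ge0$, let $e(z)=\|e^{iz}S_w(1,0;z)-\diag(1,e^{2iz})\|$.
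The Neumann series shows that $e(z)\le2\eps_N$ for large $N$ and,
with the Riemann-Lebesgue lemma, that $e(z)\to0$ as $|z|\to\infty$.
Also, $e(0)\le\frac{2c}N$.
So there is a compact annulus in $\C\setminus\{0\}$ outside which $e(z)\le\frac{3c}N$
and, for real $z$, $|\int we^{-izx}dx|\le\frac{\eps_N}N$.
Choose scales $N^{-1}\gg r_1\gg\dots\gg r_N>0$ such that, for each $z$, at most one $r_jz$ lies in this annulus.
Set
\[
u_{0,N}(x)=\sum_{j=1}^Nr_j^{-1}w(r_j^{-1}x-1),\qquad0\le x<1.
\]
The bumps have disjoint supports, and $\|u_{0,N}\|_{\FL^\infty}\le2\eps_N$.

An interval $[x,y]$ of length at most one contains each bump at most once and cuts through at most two.
The free matrices $\diag(1,e^{2iz(y-x)})$ have norm one.
Multiplying the transfer matrices, we therefore get, for large $N$,
\begin{align}
\big\|e^{iz(y-x)}S(y,x;z)-\diag(1,e^{2iz(y-x)})\big\|\le e^{3c+6\eps_N}-1\le4c.
\label{bump}
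\end{align}
The same bound holds for $\wt u_{0,N}$,
whose transfer matrices are obtained by exchanging and negating the off-diagonal entries.
For $\Im z\ge10$, the matrix $e^{iz}M$ is thus close to $\diag(1,0)$, and $|\om|\le1$.
Moreover,
\begin{align}
\exp\int_x^yu\om\,dx'=e^{iz(y-x)}\big(S_{11}(y,x;z)+S_{12}(y,x;z)\om(x)\big)
\label{exp}
\end{align}
stays within $\frac12$ of $1$, so the integral is the principal logarithm of the right-hand side.
Hence $u_{0,N}\in\B_5$.

The transfer matrix across $[0,2r_1]$ equals $\exp U_c$ at $z=0$.
By \eqref{bump} and Duhamel's formula, it tends to $\exp U_c$ for each fixed $z$.
The Fej\'er means of $c\,\delta_0$ also satisfy \eqref{bump}, and their transfer matrices have the same limits.
So the two sequences have the same limiting Floquet data.
By Theorem \ref{THM:4}, $u_N$ converges to the non-zero solution in Theorem \ref{THM:3}.
\end{proof}

\section{Reduction to a flow with bounded frequencies}\label{SEC:3}

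This section is devoted to the following transport estimates.

\begin{proposition}\label{PROP:tr}
Let $u$ be a smooth solution with $u(0)\in\B_R$.
Let $t_0\in\R$, $|t|\le1$, and $z=p+iH$ with $H\ge K$. Then
\begin{align}
\bigg|\int_\T\big(b(x,t_0+t;z)-b(x,t_0;z)\big)dx\bigg|&\les H^{-\frac12},
\label{T1}\\
\|b(\,\cdot-4pt,t_0+t;z)-b(\cdot,t_0;z)\|_{L^1}&\les H^{-1}+H|t|^{\frac12}.
\label{T2}
\end{align}
\end{proposition}

The constants will depend on $u$ only through the conserved bound \eqref{k1}.
Here $z$ is kept fixed, and we use $\ld$ and $\mu$ for running spectral parameters.

\subsection{Decomposition of the spectral plane}

\begin{lemma}\label{LEM:cells}
There are $r=r(R)\in(0,\frac14)$ and real numbers $p_j$, $j\in\Z$, with $1\le p_{j+1}-p_j\les1$,
such that $k$ extends holomorphically to
\[
D=\{|\Im\ld|>2R\}\cup\bigcup_{j\in\Z}\{|\Re\ld-p_j|<2r\}.
\]
On $D$, we have $k(\cj\ld)=\cj{k(\ld)}$, $\cos k=\Delta$, $|k-\ld|\les1$, and $|\sin k|\gtrsim e^{|\Im\ld|}$.
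\end{lemma}

\begin{proof}
The function $\Delta$ is real on $\R$.
By \eqref{k1} and the Phragm\'en-Lindel\"of principle, $|\Delta|\les e^{|\Im\ld|}$ on $\C$.
So the real translates of all discriminants satisfying \eqref{k1} form a normal family.
By \eqref{k1}, no limit $\Delta_\infty$ of this family is constant.

Each $\Delta_\infty$ takes values in $(-1,1)$ on some real interval.
For $\s=1$, this holds because $|\Delta_\infty|\le1$ on $\R$.
For $\s=-1$, the zeros of $\Delta$ are real, and by Hurwitz's theorem so are those of $\Delta_\infty$.
There is at least one zero,
since a zero-free function of exponential type which is real and bounded on $\R$ is constant.
As $\Delta_\infty^2-1$ has countably many zeros, this interval meets a vertical line on which $\Delta_\infty^2\ne1$.

By compactness, there are $r,c,C>0$, depending only on $R$,
such that every real interval of length $C$ contains a point $p_*$ with $|\Delta(p_*)|<1$ and
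\[
|\Delta^2-1|\ge c\qquad\text{for }|\Re\ld-p_*|\le2r,\ |\Im\ld|\le3R.
\]
Choose the $p_j$ among such points.
We continue $k$ down each of these rectangles, where $k'=-\Delta'/\sin k$ is bounded.
Since $|\Delta(p_j)|<1$, the continuation is real on $\R$ near $p_j$.
By Schwarz reflection, it agrees with $\cj{k(\cj\ld)}$ in the lower half-plane.
\end{proof}

Let $\Pi_j=[p_j+r,p_{j+1}-r]+i[-3R,3R]$, and let $\G_j\subset D$ be its positively oriented boundary.
For a potential in $L^2(\T)$ with the discriminant $\Delta$, and for $\mu\in D$, define
\begin{align}
Y(x;\mu)=\frac{i}{\sin k(\mu)}\Big(M(x;\mu)-\tfrac12\tr M(x;\mu)\Big).
\label{Y}
\end{align}
Then $Y^2=\Id$, $M=e^{-ikY}$, $Y(\cj\mu)^\dagger=Y(\mu)$, and $\dx Y=[A(\mu),Y]$.
Duhamel's formula gives $2\Delta'=\int_\T\tr(-i\Si M)dx$, that is,
\begin{align}
\int_\T Y_{11}(x;\mu)\,dx=k'(\mu).
\label{Y1}
\end{align}

\begin{lemma}\label{LEM:Y}
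Let $\varpi_j=H|z-p_j|^{-2}$.
For such a potential, let $\psi$ be the expanding eigenvector of $M(x;z)$, and let $\nu=|\psi_2|^2/(\psi|\psi)$. Then
\[
\sum_j\varpi_j\sup_{\G_j}|(Y\psi|\psi)|\les(\psi|\psi),\qquad
\sum_j\varpi_j\sup_{\G_j}\|Y\|\les1+\nu,\qquad
\int_\T\sup_{\G_j}\|Y\|\,dx\les1.
\]
\end{lemma}

\begin{proof}
For $\s=1$, the matrix $Y$ is bounded on $D$, and $\sum_j\varpi_j\les1$. This gives all three bounds.

Let $\s=-1$. For $v\in\C^2$, put $g_v(\mu)=(Y(\mu)v|v)$.
If $\mu\in D$ and $\Im\mu>0$, then $k(\mu)$ is not real, and by connectedness $\Im k(\mu)>0$.
Splitting $v=v_++v_-$ into expanding and contracting eigenvectors, we find
$\Re g_v=(v_+|v_+)-(v_-|v_-)\ge0$.
Since $g_v(\cj\mu)=\cj{g_v(\mu)}$, the function $g_v$ has non-negative real part on all of $D$ and is real at $p_j$.
In particular, $|g_v'|\le2\Re g_v/\operatorname{d}(\mu,\partial D)$, where $\operatorname{d}$ is the Euclidean distance.
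Integrating from $p_j$, we get
\[
\sup_{\G_j}|g_v|\les g_v(p_j)\les\Re g_v(p'+3iR),\qquad p_j\le p'\le p_{j+1}.
\]
A non-negative harmonic function dominates the Poisson integral of its values on the line $\Im\mu=3R$.
Hence $\sum_j\varpi_j\sup_{\G_j}|g_v|\les\Re g_v(z)$.

Taking $v=\psi$ proves the first bound.
The eigenvectors of $Y(z)$ are $(1,\om)^{\mathsf T}$ and $(\om_-,1)^{\mathsf T}$ with $|\om_-|<1$.
Thus $\|Y(z)\|\les(1-|\om|)^{-1}\les1+\nu$, and the second bound follows by polarization.
For the third, take $z=p_j+iK$ in the second and use \eqref{nu}.
\end{proof}

\subsection{The auxiliary flow}

Let $\varphi(k)=2t(k-p)^2$, and set
\[
f_j(k)=\varphi(k)-\ell_jk-2\pi\ell_j',\qquad\ell_j,\ell_j'\in\Z.
\]
If $|t|\jb{p_j-p}^2\le1$, take $\ell_j=\ell_j'=0$.
Otherwise, choose the integers so that $|f_j'(p_j)|\le1$ and $|f_j(p_j)|\le2\pi$.
On any disc of bounded radius about $p_j$, we then have
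\begin{align}
|f_j|+|f_j'|\les1\wedge\big(|t|\jb{p_j-p}^2\big).
\label{fj}
\end{align}

For $J\ge1$, consider the following equation in an auxiliary time $s\in[0,1]$:
\begin{align}
\partial_sU=\sum_{|j|\le J}\frac1{2\pi}\oint_{\G_j}f_j(k(\mu))\,[i\Si,Y(\mu)]\,d\mu,
\qquad U|_{s=0}=U_{u(t_0)}.
\label{aux}
\end{align}
Here $Y$ is given by \eqref{Y}, with $k$ fixed and $M$ computed from the potential at time $s$.
The right-hand side is off-diagonal and changes sign under $\dagger$, so it has the same form as $U$.
It is Lipschitz on bounded sets of $L^2(\T)$.
The mass is conserved, because
\[
\tr\big(U[i\Si,Y]\big)=-\tr\big(i\Si[U,Y]\big)=-\dx\tr(i\Si Y).
\]
Thus \eqref{aux} has a solution on $[0,1]$.

For $\ld$ not on the contours, set
\[
W(\ld)=\sum_{|j|\le J}\frac1{2\pi}\oint_{\G_j}\frac{f_j(k(\mu))Y(\mu)}{\ld-\mu}\,d\mu.
\]
Then $\tr W=0$ and $W(\ld)^\dagger=-W(\cj\ld)$.
Since $A(\mu)=A(\ld)+i(\ld-\mu)\Si$, the equation \eqref{aux} gives
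\[
\partial_sA-\dx W+[A,W]=0.
\]
Let $\Phi^J(x,s;\ld)$ solve $\partial_s\Phi^J=W\Phi^J$ with $\Phi^J|_{s=0}=\Id$.
It is periodic in $x$, and it maps solutions of $\dx\psi=A\psi$ at time $0$ to solutions at time $s$.
So $\Delta$ is conserved, and Lemma \ref{LEM:Y} applies for every $s$.
Also, $Y=\Phi^JY_0(\Phi^J)^{-1}$, where $Y_0=Y|_{s=0}$.

\begin{lemma}\label{LEM:flow}
For every $x$,
\[
\lim_{J\to\infty}\Phi^J(x,1;z)\,\mm(x,t_0;z)=e^{-2itp^2\Si}\,\mm(x-4pt,t_0+t;z)\,e^{2itp^2\Si}.
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $u$, but not on $J$ or $s$.
By the Neumann series and the conservation of mass,
$M(x;\mu)-e^{-i\mu\Si}$ is the Fourier transform of a function supported in $[-1,1]$ with $L^2$-norm at most $C_u$.
Its suprema over the rectangles $\Pi_j$ therefore form a sequence with $\ell^2$-norm at most $C_u$.
The same is true of $\sup_{\G_j}|k-\mu|$.
Indeed, $|k-\mu|\les|\cos k-\cos\mu|$ as long as $|k-\mu|$ is small.
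For large $|j|$ it is small on the top side of $\G_j$ by \eqref{asymp}, and hence on all of $\G_j$ by continuity.
It follows that
\[
\sum_j\sup_{\mu\in\G_j}\|f_j(k(\mu))Y(\mu)-f_j(\mu)\Si\|^2\le C_u.
\]
The polynomial $f_j(\mu)\Si$ contributes nothing to the integral over $\G_j$ when $\ld\notin\Pi_j$.
By the Cauchy-Schwarz and Gronwall inequalities,
\begin{align}
\|W(\ld)\|+\|\Phi^J(\ld)-\Id\|\le C_u\jb{\Im\ld}^{-\frac12}
\label{Phi}
\end{align}
on the set $\{|\Im\ld|\ge4R\}\cup\bigcup_j\{\Re\ld=p_j\}$.

For $|j|\le J$, the boundary values of $W$ on $\G_j$ satisfy $W_{\rm in}=W_{\rm out}-if_j(k)Y$.
Hence
\begin{align}
\Phi^J_{\rm in}=\Phi^J_{\rm out}\,e^{-isf_j(k)Y_0},
\label{jump}
\end{align}
as both sides solve the same equation in $s$.
Because $\ell_j$ and $\ell_j'$ are integers,
\[
e^{-i\varphi(k)Y_0}=e^{-if_j(k)Y_0}\big(M|_{s=0}\big)^{\ell_j},
\]
and the last factor is entire.
Therefore the function $G^J=\Phi^J(x,1)e^{-i\varphi(k)Y_0}$, defined outside the rectangles,
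extends holomorphically to $\Pi_j$ for $|j|\le J$.
By \eqref{Phi} and the maximum principle, $\|G^J\|\le e^{C_u\jb\ld^2}$ for $p_{-J}\le\Re\ld\le p_{J+1}$.
Any limit point $G^\infty$ of this sequence is entire of finite order and satisfies \eqref{sym}.
By \eqref{Phi}, $G^\infty e^{i\varphi(k)Y_0}$ is bounded for $\Im\ld\ge K$ and tends to $\Id$ as $\Im\ld\to\infty$.

The entire function $G=e^{-2itp^2\Si}\Psi(x-4pt,t_0+t)\Psi(x,t_0)^{-1}$ has the same properties.
Indeed, $Y_0=\mm(x,t_0)\Si\,\mm(x,t_0)^{-1}$, so that
\[
Ge^{i\varphi(k)Y_0}=e^{-2itp^2\Si}\,\mm(x-4pt,t_0+t)\,e^{2itp^2\Si}\,\mm(x,t_0)^{-1},
\]
and \eqref{asymp} applies.
Thus $G(G^\infty)^{-1}$ is bounded for $|\Im\ld|\ge K$, and hence on $\C$.
It is therefore equal to $\Id$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:tr}}

Let $\psi=\Phi^J(x,s;z)m(x,t_0;z)$, which is the expanding eigenvector at time $s$, and let $b^J=\frac12\log(\psi|\psi)$.
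Then
\[
\partial_sb^J=\frac{(V\psi|\psi)}{2(\psi|\psi)},\qquad V=W(z)-W(\cj z).
\]
On $\G_j$, the kernel of $V$ satisfies $\big|\frac1{z-\mu}-\frac1{\cj z-\mu}\big|\les\varpi_j$.
By Lemma \ref{LEM:Y} and \eqref{fj},
\begin{align}
|\partial_sb^J|\les1,\qquad\|V\|\les1+\nu.
\label{V}
\end{align}
By Lemma \ref{LEM:flow} and bounded convergence,
$\int_0^1\partial_sb^Jds$ tends in $L^1(\T)$ to $b(x-4pt,t_0+t;z)-b(x,t_0;z)$.
So it suffices to estimate $\partial_sb^J$ uniformly in $s$ and $J$.

Considering the cases $\nu\le\frac14$ and $\nu>\frac14$ separately, we deduce from \eqref{V} that
\[
\big|\partial_sb^J-\tfrac12V_{11}\big|\les\nu^{\frac12}+\nu.
\]
By \eqref{nu}, the right-hand side has integral $O(H^{-\frac12})$.
Since $k$ is single-valued on $\G_j$ and $f_j$ is a polynomial, $\oint_{\G_j}f_j(k)k'd\mu=0$.
Hence, by \eqref{Y1},
\[
\bigg|\int_\T W_{11}(z)dx\bigg|
=\bigg|\sum_{|j|\le J}\frac1{2\pi}\oint_{\G_j}f_j(k)k'\Big(\frac1{z-\mu}-\frac1{z-p_j}\Big)d\mu\bigg|
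\les\sum_j\frac1{|z-p_j|^2}\les\frac1H.
\]
The same bound holds at $\cj z$. This proves \eqref{T1}.

For \eqref{T2}, use \eqref{V} on the set $\{\nu>\frac14\}$, which has measure $O(H^{-1})$.
Elsewhere, $|\partial_sb^J|\les\|V\|$.
By \eqref{fj} and the last bound in Lemma \ref{LEM:Y},
\[
\|\partial_sb^J\|_{L^1}\les\frac1H+\sum_j\frac{H\,\big(1\wedge(|t|\jb{p_j-p}^2)\big)}{H^2+(p_j-p)^2}
\les\frac1H+H|t|^{\frac12}.
\]
The proof of Proposition \ref{PROP:tr} is complete.

\section{Uniform asymptotics: Proofs of Propositions \ref{PROP:main} and \ref{PROP:short}}\label{SEC:4}

In this section, $u$ is a smooth solution with $u(0)\in\B_R$, and $|t|\le T$.
The exponent $\gamma>0$ depends on $q$ and may decrease from line to line.

\subsection{Velocity averaging}

\begin{lemma}\label{LEM:avg}
Let $\Im z=\ka\ge K$, and let $I\subset[-T,T]$ be an interval. Then
\begin{align}
\|b(\cdot,t;z)\|_{L^\infty}&\les\ka^{-\frac12}+|k(z)-z|\les1,
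\label{b1}\\
\fint_I\|b(\cdot,t;z)\|_{L^1}dt&\les\ka^{-\frac1{12}}+(\ka|I|)^{-\frac12},
\label{b2}\\
\|b(\cdot,t;z)-b(\cdot,0;z)\|_{L^1}&\les\ka^{-\frac1{12}}+|tz|^{\frac12}.
\label{b3}
\end{align}
\end{lemma}

\begin{proof}
At $t=0$, we have $b=\Re\phi+\frac12\log(1+\s|\om|^2)$, and the logarithm is $O(\nu)$.
So \eqref{nu} and \eqref{T1} give
\begin{align}
\bigg|\int_\T b(x,t;z)\,dx\bigg|\les(\Im z)^{-\frac12}.
\label{mean}
\end{align}
Together with \eqref{BV}, this proves \eqref{b1}, and hence \eqref{P1}.

For the other bounds, we may assume that $H=\ka^{\frac16}\ge K$.
Write $b_p(x,t)=b(x,t;p+iH)$, and let $P(p)$ be the Poisson kernel at $z$ of the half-plane above the line $\R+iH$.
A direct computation gives
\begin{align}
4\partial_z\partial_{\cj z}\,b=2\s e^{-4b}|d|^2,\qquad d:=m_1\partial_zm_2-m_2\partial_zm_1.
\label{Lap}
\end{align}
Thus $\s b$ is bounded and subharmonic, and $\s\big(\int Pb_p\,dp-b\big)\ge0$.
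By \eqref{mean}, the mean of this function is $O(H^{-\frac12})$, and therefore so is its $L^1$-norm.
With \eqref{T2}, we obtain, for $|s|\le\ka^{-\frac12}$,
\begin{align}
\|b(\cdot,t_0+s;z)-F(\cdot,s)\|_{L^1}\les\ka^{-\frac1{12}},
\qquad
F(x,s)=\int_\R P(p)\,b_p(x+4ps,t_0)\,dp.
\label{F}
\end{align}

The mean of $F$ is $O(\ka^{-\frac1{12}})$.
For the remaining Fourier modes, Plancherel's identity in $s$ yields
\[
\sum_{n\ne0}\int_\R|\ft F(n,s)|^2ds
=\sum_{n\ne0}\frac1{4|n|}\int_\R P(p)^2|\ft{b_p}(n,t_0)|^2dp\les\frac1\ka.
\]
This proves \eqref{b2} when $|I|\le\ka^{-\frac12}$.
The general case follows by dividing $I$ into intervals of length comparable to $\ka^{-\frac12}$.

In \eqref{b3}, we may assume that $|tz|\le1$. Take $t_0=0$ in \eqref{F}. By \eqref{BV},
\[
\|F(\cdot,t)-F(\cdot,0)\|_{L^1}\les\int_\R P(p)\,(1\wedge|pt|)\,dp\les|tz|^{\frac12}.\qedhere
\]
\end{proof}

\subsection{Estimates on the Floquet solution}

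Let $Q=[-\pi L,\pi L]+i[1,2]$, and let $Q'$ and $Q''$ be its closed neighborhoods of radii $\frac14$ and $\frac12$.
From now on, $\ka$ and $\ka'$ are dyadic numbers of size at least $2K$. Define
\begin{gather*}
\rho_\ka(x,t)=\sup_{z\in\ka Q'}|m_2|,\qquad
\beta_\ka(t)=\fint_{\ka Q''}\|b(\cdot,t;z)\|_{L^\infty},\qquad
\eta_\ka(t)=1\wedge\sum_{\ka'\ge\ka}\beta_{\ka'}(t)^{\frac12}.
\end{gather*}
Averages in $z$ are taken with respect to area.
Let $\chi_z=m_1/|m_1|$, with $\chi_z=1$ where $m_1=0$.

Since $|m_1|^2=e^{2b}-\s|m_2|^2$ and $b$ is bounded, we can fix a small $c_0>0$ such that,
for $x$ outside $E_\ka(t)=\{\rho_\ka>c_0\}$ and $z\in\ka Q'$,
\begin{align}
|m_1|\sim1,\qquad\log|m_1|=b+O(\rho_\ka^2).
\label{good}
\end{align}

\begin{lemma}\label{LEM:m}
We have
\begin{gather}
\|\rho_\ka(\cdot,t)\|_{L^2}^2\les\ka^{-1},\qquad
\|\beta_\ka\|_{L^q_T}+\|\eta_\ka\|_{L^q_T}\les\ka^{-\gamma},
\label{m1}\\
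1\wedge\rho_\ka\les\eta_\ka,\qquad\ka\sup_{\ka Q'}|d|\les\eta_\ka.
\label{m2}
\end{gather}
For $z,z'\in\ka Q$ and space-time points $X$ and $X'$,
\begin{align}
|\chi_z(X)-\chi_{z'}(X)|&\les\rho_\ka(X)^2+\fint_{\ka Q'}|b(X)|,
\label{m3}\\
\bigg|\frac{\chi_z(X)}{\chi_z(X')}-\frac{\chi_{z'}(X)}{\chi_{z'}(X')}\bigg|
&\les\rho_\ka(X)^2+\rho_\ka(X')^2+\fint_{\ka Q'}|b(X)-b(X')|.
\label{m4}
\end{align}
\end{lemma}

\begin{proof}
The first bound in \eqref{m1} follows from $|m_2|^2=e^{2b}\nu$, \eqref{nu}, and the mean value inequality.
By \eqref{BV}, the bounded function $b$ satisfies a one-sided Lipschitz condition, so
$\|b\|_{L^\infty}^2\les\|b\|_{L^1}$.
The second bound in \eqref{m1} then follows from \eqref{b1} and \eqref{b2}.

Test \eqref{Lap} against a cutoff which is supported in $\ka Q''$ and equals one near $\ka Q'$.
Since $d$ is holomorphic, we get $\ka^2|d|^2\les\beta_\ka$ on $\ka Q'$.
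The spherical derivative of $\om$ in $z$ is $|d|/|m|^2\les|d|$, and $\om\to0$ as $z\to i\infty$.
Hence $\dist(\om,0)\les\eta_\ka$ on $\ka Q'$. This proves \eqref{m2}.

The estimates \eqref{m3} and \eqref{m4} are trivial if one of the points belongs to $E_\ka$.
Otherwise, $\log m_1$ is holomorphic on $\ka Q'$.
The oscillation of a holomorphic function on $\ka Q$ is bounded by
the average of the absolute value of its real part over $\ka Q'$.
Apply this to $\log m_1(X)$ and to $\log m_1(X)-\log m_1(X')$, and use \eqref{good}.
\end{proof}

If $\sum_{\ka'\ge\ka}\eta_{\ka'}(t)$ is small, then $E_{\ka'}(t)$ is empty for all $\ka'\ge\ka$.
We can then estimate $\log|m_1|$ by \eqref{good} and the mean value property.
We estimate $\chi_z-1$ by summing \eqref{m3} over the scales, using \eqref{asymp}. Hence
\begin{align}
1\wedge\sup_{z\in\ka Q}\|m(\cdot,t;z)-e_1\|_{L^\infty}\les\sum_{\ka'\ge\ka}\eta_{\ka'}(t).
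\label{m5}
\end{align}
In view of \eqref{m1}, this proves \eqref{P2}.

\begin{proof}[Proof of Proposition \ref{PROP:short}]
Take $L=T=1$. At $z=i\ka$, we have $1\wedge|m-e_1|\les|b|+\rho_\ka+|\chi_{i\ka}-1|$.
The first two terms are controlled by \eqref{b1} and \eqref{m1}.
Let $\ka_*\ge\ka$ be dyadic with $\ka_*\tau\sim1$.
Since $|\chi_{i\ka'}(x,0)-1|\les\eps$ for $\ka'\ge\ka$,
\[
|\chi_{i\ka}(x,t)-1|\les\eps
+\bigg|\frac{\chi_{i\ka}(x,t)}{\chi_{i\ka}(x,0)}-\frac{\chi_{i\ka_*}(x,t)}{\chi_{i\ka_*}(x,0)}\bigg|
+|\chi_{i\ka_*}(x,t)-1|.
\]
Write the last two terms as telescoping sums.
Use \eqref{m4} and \eqref{b3} for the scales $\ka\le\ka'<\ka_*$,
and \eqref{m3} and \eqref{b2} for $\ka'\ge\ka_*$.
Taking \eqref{b1} into account, we bound the space-time average by
\[
\eps+\sum_{\ka'\ge\ka}\Big((\ka')^{-\frac1{12}}+\eps\wedge(\ka'\tau)^{\frac12}\wedge(\ka'\tau)^{-\frac12}\Big)
\les\eps^{\frac12}+\ka^{-\frac1{12}}.\qedhere
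\]
\end{proof}

\subsection{Recovery of the solution: Proof of \eqref{P3}}

Set $w(z)=2iz\int_\T\zeta(x,t;z)\,dx$.
By \eqref{asymp}, $w(i\ka)\to\s\cj{\ft u(0,t)}$ as $\ka\to\infty$.

\begin{lemma}\label{LEM:w}
For $z,z'\in\ka Q$,
\[
|w(z)-w(z')|\les\eta_\ka\Omega_\ka,
\qquad
\Omega_\ka:=1+\sum_{\ka'\ge\ka}1\wedge(\ka\beta_{\ka'}).
\]
\end{lemma}

\begin{proof}
Fix $t$, and write $E$, $\rho$, and $\eta$ for $E_\ka$, $\rho_\ka$, and $\eta_\ka$.
By \eqref{m2},
\[
|\zeta-\ind_{E^c}\,\om|\les(1\wedge\rho)^3\les\eta\rho^2.
\]
Thus $w=w_0+O(\eta)$, where $w_0=2iz\int_{E^c}\om\,dx$ is holomorphic on $\ka Q'$.
Differentiating $\dx m=(A+ik)m$ in $z$, we find
\begin{align}
\dx d=2i(kd+m_1m_2).
\label{dx}
\end{align}
Since $\partial_z\om=d/m_1^2$, it follows that
\[
w_0'(z)=\int_\T g\,\dx d\,dx-2i(k-z)\int_\T g\,d\,dx,\qquad g=\ind_{E^c}\,m_1^{-2}.
\]
The second term is $O(\eta/\ka)$.

For the first term, we need some regularity of $g$.
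Let $|h|\le\ka^{-1}$.
Summing \eqref{m4} over the scales and using \eqref{BV}, we obtain
\[
\|\chi_z(\cdot+h)-\chi_z\|_{L^1}\les\sum_{\ka'\ge\ka}\Big(\frac1{\ka'}+|h|\wedge\beta_{\ka'}\Big)\les\frac{\Omega_\ka}\ka.
\]
By \eqref{good}, $g=\cj{\chi_z}^{\,2}e^{-2b}+O(\rho^2)$ on all of $\T$.
Hence $\|g(\cdot+h)-g\|_{L^1}\les\Omega_\ka/\ka$.
So the average $g_\ka(x)=\ka\int_x^{x+1/\ka}g\,dx'$ satisfies
\[
|g_\ka|\les1,\qquad\|\dx g_\ka\|_{L^1}+\ka\|g-g_\ka\|_{L^1}\les\Omega_\ka.
\]
By \eqref{m2} and \eqref{dx}, we have $|\dx d|\les\eta+\rho(1+\rho)\les\eta(1+\rho^2)$. Therefore
\[
\bigg|\int_\T g\,\dx d\,dx\bigg|
\les\|\dx g_\ka\|_{L^1}\|d\|_{L^\infty}+\eta\int_\T|g-g_\ka|(1+\rho^2)\,dx
\les\frac{\eta\,\Omega_\ka}\ka.
\]
Integrating $w_0'$ from $z$ to $z'$ completes the proof.
\end{proof}

By \eqref{m1}, $\|\Omega_\ka\|_{L^{2q}_T}\les\log\ka$, and so $\|\eta_\ka\Omega_\ka\|_{L^q_T}\les\ka^{-\gamma}$.
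Summing Lemma \ref{LEM:w} over the scales gives
\[
\big\|\s\cj{\ft u(0,t)}-w(z)\big\|_{L^q_T}\les\ka^{-\gamma},\qquad z\in\ka Q.
\]
Apply this to $u^{(n)}$ at $z=i\ka+\pi n$. By \eqref{Gal}, the result is \eqref{P3}.

\subsection{High frequencies: Proof of \eqref{P4}}

Let $\zeta=\zeta(\cdot,t;i\ka)$.
By \eqref{m2}, we have $0\le\nu-|\zeta|^2\les\eta_\ka\nu$. Hence \eqref{nu} gives
\[
4\ka\sum_n|\ft\zeta(n)|^2=2\s\big(\ka-\Im k(i\ka)\big)+O(\eta_\ka).
\]
As in Section \ref{SEC:2}, \eqref{P3} implies that $\|u\|_{X^2_T}\les1$.
For fixed $L$, it also implies that
\[
\sum_{|n|\le L\ka}\bigg(4\ka|\ft\zeta(-n)|^2-\frac{\ka|\ft u(n)|^2}{\ka^2+\pi^2n^2}\bigg)\longrightarrow0
\quad\text{in }L^1_T
\]
as $\ka\to\infty$, uniformly in $u$.
The terms with $|n|>L\ka$ in \eqref{P4} contribute $O(L^{-1})$.
It remains to estimate $\ka\|P_{>L\ka}\zeta\|_{L^2}^2$, where $P_{>L\ka}$ is the projection onto $|n|>L\ka$.
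This quantity is $O(1)$ at all times.

We now use the rectangle $Q=[-\pi,\pi]+i[1,2]$, so that constants do not depend on $L$.
Let $\eps>0$ be small.
Outside a set of times whose measure tends to zero as $\ka\to\infty$, we have $\sum_{\ka'\ge\ka}\eta_{\ka'}\le\eps$.
At such a time, \eqref{m5} gives $m=e_1+O(\eps)$ at $z=iy$ for all $y\ge\ka$.
Cauchy's estimate, \eqref{m1}, and \eqref{dx} give
$\|d\|_{L^2}\les y^{-\frac32}$ and $\|\dx d\|_{L^2}\les y^{-\frac12}$ there.
Since $\zeta=(1+O(\eps))\,\om$ and $\om(i\ka)=-\int_{i\ka}^{i\infty}m_1^{-2}d\,dz$, we conclude that
\[
\|P_{>L\ka}\zeta\|_{L^2}\les\int_\ka^\infty y^{-\frac32}\Big(\eps+1\wedge\frac y{L\ka}\Big)dy
\les\ka^{-\frac12}\big(\eps+L^{-\frac12}\big).
\]
Letting $\ka\to\infty$, then $\eps\to0$ and $L\to\infty$, we obtain \eqref{P4}.
This finishes the proof of Proposition \ref{PROP:main}.

\appendix

\section{On the Riccati equation for approximations of a measure}\label{SEC:A}

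\begin{lemma}\label{LEM:A}
Let $u_0$ be as in Theorem \ref{THM:1}, and let $u_{0,N}\to u_0$ tamely.
Then all $u_{0,N}$ belong to $\B_R$ for some $R$, and their Floquet data converge.
If $u_0$ has no atoms, then
\[
\lim_{H\to\infty}\sup_N\sup_{\Im z\ge H}\Big(|k_N(z)-z|+\|\mm_N(\cdot,0;z)-\Id\|_{L^\infty}\Big)=0.
\]
\end{lemma}

\begin{proof}
Write $v_N=u_{0,N}$ and $\Lambda=\sup_N\|v_N\|_{L^1}$, which is finite by weak-$*$ convergence.
The arguments below apply equally to $\wt v_N$.

\smallskip\noi
{\it Step 1: Bounds.}
Let $H=\Im z$. If $\s=-1$, then \eqref{Ric} gives
\[
\dx|\om|^2=-4H|\om|^2+2\Re(v_N\om)(1-|\om|^2).
\]
The period map thus preserves the closed unit disc, and Brouwer's theorem provides a periodic solution with $|\om|\le1$.

For either sign, suppose that $\theta>\max_x|u_0(\{x\})|$ and $\eps>0$ satisfy $\theta+2\eps<\frac\pi2$.
By Definition \ref{DEF:tame} and compactness, there is $l>0$ such that
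$\int_I|v_N|dx\le\theta(1+|I|/l)$ for all intervals $I$ and all $N$.
Assume that $H\sin2\eps\ge\Lambda+\theta/l$.
The function $\alpha=\arctan|\om|$ satisfies $\dx\alpha\le|v_N|-H\sin2\alpha$.

Let $x_0$ minimize the periodic function $\int_0^x|v_N|dx'-x\|v_N\|_{L^1}$, and start with $\alpha(x_0)\le\eps$.
Suppose that $x>x_0$ and $\alpha(x)>\eps$, and let $x'$ be the last point before $x$ at which $\alpha=\eps$.
As long as $\alpha\le\frac\pi2-\eps$, we have
\[
\alpha(x)\le\eps+\int_{x'}^x|v_N|\,dy-(x-x')H\sin2\eps\le\eps+\theta.
\]
By continuity, this bound persists.
For $x=x_0+1$, the integral is at most $\Lambda(x-x')$ by the choice of $x_0$, so $\alpha(x_0+1)\le\eps$.
Brouwer's theorem gives a periodic solution with $|\om|\le\tan(\theta+\eps)$.

In all cases, $|\int_x^yv_N\om\,dx'|\le\Lambda\|\om\|_{L^\infty}$ for $|x-y|\le1$.
Hence $sv_N\in\B_R$ for all $N$ and $s\in[0,1]$, with a single $R$.
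If $u_0$ has no atoms, then $\theta$ and $\eps$ can be taken arbitrarily small, and the last assertion follows.

\smallskip\noi
{\it Step 2: Transfer matrices.}
Fix $z$, and let $x<y$ be points that are not atoms. We claim that $S_N(y,x;z)$ converges.
By Definition \ref{DEF:tame}, $\int_Iv_Ndx\to u_0(I)$ whenever the endpoints of $I$ are not atoms.
Let $I$ be a short interval of this kind around an atom of weight $c=|c|e^{i\vartheta}$.
By the Cauchy-Schwarz inequality,
\[
\bigg(\int_I\big|v_N-e^{i\vartheta}|v_N|\big|dx\bigg)^2
\le2\Lambda\int_I\big(|v_N|-\Re(e^{-i\vartheta}v_N)\big)dx.
\]
The upper limit of the right-hand side tends to zero as $I$ shrinks.
So, for short $I$ and large $N$, the transfer matrix across $I$ is arbitrarily close to $\exp U_c$.

Given $\eps>0$, remove such intervals around the finitely many atoms of mass at least $\frac\eps2$.
Divide the rest of $[x,y]$ into finitely many intervals $I$, whose endpoints are not atoms,
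with $\limsup_N\int_I\|A_N\|dx\le\eps$.
Across each of them, the transfer matrix is $\Id+\int_IA_Ndx+O(\eps\int_I\|A_N\|dx)$ for large $N$,
and $\int_IA_Ndx$ converges.
The product is therefore Cauchy up to an error $O(\eps)$, which proves the claim.

\smallskip\noi
{\it Step 3: Floquet data.}
The eigenvalues of $M_N(x;z)$ are uniformly separated for $\Im z\ge2R$.
So $\om_N(x)$ converges when $x$ is not an atom, and by \eqref{exp} so does $\exp\int_x^yv_N\om_Ndx'$.
Now replace $v_N$ by $sv_N$.
The resulting exponentials are equicontinuous in $s\in[0,1]$, bounded away from zero, and convergent for each $s$.
Their logarithms are continuous in $s$ and vanish at $s=0$.
Hence $\int_x^yv_N\om_Ndx'$ converges.
Taking $y=x+1$ gives the convergence of $k_N$.
Averaging $\phi_N(x)-\phi_N(y)$ in $y$ gives that of $\phi_N(x)$.
\end{proof}

\end{document}
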